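\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RE}{\operatorname{Re}}
\newcommand{\bU}{\bar U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\eps}{\varepsilon}

\title[Nonlinear stability of inviscid roll waves]
{Nonlinear stability of roll waves for the inviscid Saint-Venant equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

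\begin{document}
\begin{abstract}
In this paper, we prove that spectrally stable roll waves of the inviscid Saint-Venant equations are nonlinearly stable on the whole line. Perturbations are Lipschitz between the shocks and square summable over the cells. The entropy solution is global, no shock is created or lost, and the flow converges, uniformly over the cells, to a nearby train of roll waves. The shocks may be strong and the background train need not be periodic. The proof combines a weighted estimate of the weak waves crossing the shocks with averaged equations whose errors are quadratic. We then verify the spectral condition for an interval of wavelengths when the Froude number is close to $2$, so that the stability of these waves is unconditional.
\end{abstract}
\maketitle

\section{Introduction}

We study the global existence and the large-time behaviour of shallow water flows which carry infinitely many strong shocks down an inclined plane. Such flows obey the inviscid Saint-Venant equations
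\begin{equation}\label{SV}
\begin{cases}
h_t+q_x=0,\\[1mm]
q_t+\Big(\dfrac{q^2}{h}+\dfrac{h^2}{2F^2}\Big)_x=h-\dfrac{q^2}{h^2}.
\end{cases}
\end{equation}
Here $h>0$ is the depth, $q=hu>0$ is the discharge, and $F$ is the Froude number. We abbreviate \eqref{SV} as $U_t+f(U)_x=g(U)$ with $U=(h,q)$. We always take $F>2$, so that uniform flow is unstable, and we put
\[
c=1+\frac1F,\qquad s=\frac{F-2}{2}.
\]
Let $[\,\cdot\,]$ be the left value minus the right value at a jump. The Rankine--Hugoniot conditions say that the jump has speed $[q]/[h]$ and that
\begin{equation}\label{RH}
\Big[\frac{q^2}{h}+\frac{h^2}{2F^2}\Big]=\frac{[q]^2}{[h]}.
\end{equation}

The background solutions are built from the smooth travelling wave $\bU(x-ct)$, where $\bU=(H,cH-1/F)$ and
\begin{equation}\label{profile}
H'=\frac{F^2H^2-(2F+1)H+1}{H^2+H+1},\qquad H(0)=1.
\end{equation}
The function $H(\xi)$ is analytic on $\mathbb R$, with $H'>0$ and $H>1/F$. For $p<0$ define $P(p)>0$ by
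\[
H(p)H(P)\big(H(p)+H(P)\big)=2.
\]
Then $\bU(P(p))$ on the left and $\bU(p)$ on the right form a Lax shock of speed $c$. Given negative numbers $\mathbf p=(p_j)_{j\in\mathbb Z}$, place the restrictions of $\bU$ to the intervals $[p_j,P(p_{j+1})]$ side by side. The result is an entropy solution moving with speed $c$, which we call the \emph{train} $\mathbf p$. Constant sequences give the periodic roll waves of Dressler \cite{Dr}. Each cell of a train contains a sonic point, at $\xi=0$.

To state the spectral condition, set
\[
\varpi=-\frac1{FH},\quad \bar u=c+\varpi,\quad a=\frac H{F^2}-\varpi^2,\quad
b_1=1+\frac{2\bar u\varpi}{H},\quad b_0=\frac{2\bar u}{H}+2\varpi'.
\]
Let $\psi(\xi,\lambda)$ be the solution, analytic in both variables, of
\begin{equation}\label{ode}
(a\psi')'=(b_1+2\lambda\varpi)\psi'+\lambda(\lambda+b_0)\psi,\qquad \psi(0,\lambda)=1
\end{equation}
(see Lemma \ref{lem-psi}). For the shock with parameter $p$, put $\nu=[aH']/[H]$ and
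\begin{equation}\label{Dpm}
\cB=a\psi'-(2\lambda\varpi+\nu)\psi,\qquad
D_+(\lambda)=\cB(P(p),\lambda),\qquad D_-(\lambda)=\cB(p,\lambda).
\end{equation}
For $\lambda\ne0$ with $\RE\lambda\ge0$, the periodic wave with parameter $p$ has a normal mode with growth rate $\lambda$ and Floquet multiplier $e^{i\theta}$ exactly when
\[
\mathcal D(\lambda,\theta):=D_+(\lambda)-e^{i\theta}D_-(\lambda)=0.
\]
Apart from normalization and a factor $\lambda$, this is the periodic Evans--Lopatinski determinant of \cite{JNRYZ}. One always has $\mathcal D(0,0)=0$. Our assumptions are as follows.
\begin{enumerate}[(H1)]
\item All $p_j$ lie in a compact set $\cK\subset(-\infty,0)$. For each $p\in\cK$, the only zero of $\mathcal D$ with $\RE\lambda\ge0$ and $\theta\in[-\pi,\pi]$ is $(0,0)$.
\item For each $p\in\cK$ there is $c_p>0$ such that the zeros of $\mathcal D$ near $(0,0)$ with real $\theta$ satisfy $\RE\lambda\le-c_p\theta^2$.
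\item The initial data $U_0$ are Lipschitz on each cell of a partition $\cdots<x_j^0<x_{j+1}^0<\cdots$ of $\mathbb R$, and satisfy \eqref{RH} at each $x_j^0$.
\end{enumerate}

\begin{definition}
A piecewise Lipschitz entropy solution consists of $C^1$ curves $\cdots<x_j(t)<x_{j+1}(t)<\cdots$ and a function $U$ such that
\begin{enumerate}[1)]
\item on bounded time intervals, $U$ is Lipschitz between consecutive curves, uniformly in $j$, and satisfies \eqref{SV} almost everywhere;
\item each curve is a Lax shock of the second family.
\end{enumerate}
\end{definition}

Let $\phi_j$ be the increasing affine map of $[p_j,P(p_{j+1})]$ onto $[x_j(t),x_{j+1}(t)]$. We measure the distance to the train $\mathbf p$ in the $j$th cell by
\[
e_j(t;\mathbf p)=\big|x_{j+1}(t)-x_j(t)-P(p_{j+1})+p_j\big|
+\|U(\phi_j(\cdot),t)-\bU\|_{W^{1,\infty}(p_j,P(p_{j+1}))}.
\]
Our first result is that spectral stability implies nonlinear stability.

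\begin{theorem}\label{thm-main}
Assume $\mathrm{(H1)}$--$\mathrm{(H3)}$. There are $\eps_0,C>0$, depending only on $F$ and $\cK$, such that if
\[
\eps^2:=\sum_{j\in\mathbb Z}e_j(0;\mathbf p)^2\le\eps_0^2,
\]
then \eqref{SV} has a unique global piecewise Lipschitz entropy solution with data $U_0$, and the following hold.
\begin{enumerate}[(i)]
\item The solution stays close to the train:
\[
\sup_{t\ge0}\sum_j\big(e_j(t;\mathbf p)^2+|\dot x_j-c|^2\big)
+\int_0^\infty\sum_j|\dot x_{j+1}-\dot x_j|^2\,dt\le C\eps^2.
\]
\item There is a train $\mathbf p^\infty$ with $\|\mathbf p^\infty-\mathbf p\|_{\ell^2}\le C\eps$ such that
\[
\lim_{t\to\infty}\ \sup_j\big(e_j(t;\mathbf p^\infty)+|\dot x_j(t)-c|\big)=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In general $\mathbf p^\infty\neq\mathbf p$, since $U_0$ may itself be another train. The theorem covers all small piecewise $H^2$ perturbations which satisfy $\mathrm{(H3)}$, with no $L^1$ condition. The displacements of the shocks may be unbounded in $j$. No rate of convergence is asserted.
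\end{remark}

Our second result provides waves for which the hypotheses hold.

\begin{theorem}\label{thm-spec}
There are $F_0>2$ and a compact interval $\cK_0\subset(-\infty,\log(1-1/\sqrt2))$ of positive length such that the spectral conditions in $\mathrm{(H1)}$--$\mathrm{(H2)}$ hold for all $F\in(2,F_0)$ and $p\in\cK_0$. For these $F$, every train with parameters in $\cK_0$, periodic or not, is therefore stable in the sense of Theorem \ref{thm-main}.
\end{theorem}

The plan of the proof comes from the work of Xiang, Zhang and Zhao \cite{XZZ} on steady reacting flow between a wall and a strong contact discontinuity. They exploit a reflection coefficient smaller than one, through a weighted functional, to show that the weak waves in the layer are integrable along it. They then average across the layer and obtain reduced equations with quadratic errors. We take both steps in each cell of a train. For suitable weights, the transmission coefficient of a shock is smaller than one, whatever its strength. Averaging then gives reduced equations for two slow parameters, the local wave speed and the amplitude of the shock.

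Here, however, the two steps must be closed together. The source term keeps producing weak waves, so the weighted estimate only controls derivatives in terms of a weaker norm. There is no spectral gap, and each shock has a neutral mode of its own. We recover the missing dissipation from the reduced equations, by a functional whose flux telescopes along the train. An adiabatic invariant controls each neutral mode. Since the argument treats one shock at a time, it does not use periodicity. Regarding $D_-/D_+$ as a transfer function with a storage function is borrowed from control theory \cite{SH,Wi}. The correction of the derivatives by lower order terms follows Lax \cite{Lax}, and plays the role of the compensators in \cite{RZ2,YZ}.

The stability of Dressler's waves was studied formally, through modulation equations, in \cite{BL}. Noble set up the spectral problem \cite{No1} and proved that the roll wave structure persists for a short time \cite{No2}. The closest earlier works are \cite{JNRYZ} and \cite{RZ2}. Johnson, Noble, Rodrigues, Yang and Zumbrun \cite{JNRYZ} analysed the determinant, including its low frequency behaviour and the infinite family of neutral modes, and found numerically a large region of stable waves. Rodrigues and Zumbrun \cite{RZ2} proved linear damping estimates in $H^k$ under a high frequency stability condition. Nonlinear stability is known to follow from spectral stability for viscous roll waves \cite{JZN,RZ1}, and for certain single shocks without sonic points \cite{FR,YZ}. Sonic points were treated for scalar laws in \cite{DR}. To our knowledge, no inviscid roll wave of \eqref{SV} had been proved nonlinearly stable, and full spectral stability had only been checked numerically. Outside the range of Theorem \ref{thm-spec}, (H1)--(H2) remain hypotheses.

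Section \ref{sec-local} contains the estimates in one cell and at one shock. In Section \ref{sec-global} we derive the averaged equations and prove Theorem \ref{thm-main}. Theorem \ref{thm-spec} is proved in Section \ref{sec-spec}.

\section{Local estimates of solutions of the Saint-Venant equations}\label{sec-local}

Unless stated otherwise, $C$ and the bounds in $O(\cdot)$ depend only on $F$ and $\cK$.

\subsection{Normal modes}
The characteristic speeds of $\bU$ relative to the wave are
\[
a_1=\varpi-\sqrt H/F,\qquad a_2=\varpi+\sqrt H/F.
\]
Thus $a=-a_1a_2$, $a_1<\min(a_2,0)$, and $a_2$ has the sign of $\xi$. Equation \eqref{profile} gives $aH'=H-\bar u^2$ and
\begin{equation}\label{sonic}
a_2'(0)=s,\quad a_1(0)=2\varpi(0)=-\frac2F,\quad a'(0)=b_1(0)=\mu:=\frac{2s}F,\quad b_0(0)=\frac{2(F+1)}3.
\end{equation}
Write $H=1+\frac{4s}3z$. Then $z$, $a_1$, $a_2/s$, $b_1/s$, $b_0$, $P$ and $\nu/s$ are analytic in $s$ up to $s=0$, where
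\begin{equation}\label{limit}
\begin{gathered}
z'=1+z,\quad z=e^\xi-1,\quad a_1=2\varpi=-1,\quad a_2/s=z,\\
b_1/s=1+2z,\quad b_0=2,\quad z(P)=-z(p),\quad \nu/s=1.
\end{gathered}
\end{equation}

Let $A=Df(\bU)-c$ and $B=Dg(\bU)$. For $V=(V_h,V_q)$ put
\[
\fm V=V_q-cV_h,\qquad \fh V=aV_h+2\varpi\,\fm V.
\]
These are the linearized fluxes of mass and momentum in the moving frame. The linearized equation $\lambda V+(AV)'=BV$ reads
\begin{equation}\label{linV}
\lambda V_h+(\fm V)'=0,\qquad \lambda\fm V+(\fh V)'=b_1V_h-\frac{2\bar u}H\fm V.
\end{equation}
At a shock displaced by $y$, the linearized jump conditions are
\begin{equation}\label{linRH}
\lambda y[H]=[\fm V],\qquad [\fh(V+y\bU')]=0.
\end{equation}
For $\lambda\neq0$, the substitution $\fm V=-\lambda\psi$, $V_h=\psi'$ turns \eqref{linV} into the differential equation in \eqref{ode}. After elimination of $y$, it turns \eqref{linRH} into $[a\psi'-(2\lambda\varpi+\nu)\psi]=0$. This explains \eqref{Dpm}.

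\begin{lemma}\label{lem-psi}
\begin{enumerate}[(i)]
\item Problem \eqref{ode} has a solution which is analytic in $\xi$, $\Lambda=\lambda/s$ and $s$, for $\RE\Lambda>-1$ and $s\ge0$. Moreover $\psi(\cdot,0)=(cH-3/F)/\mu$ and $D_+(0)=D_-(0)$.
\item If $\RE\lambda\ge0$, every $H^1$ solution of \eqref{linV} on an interval with endpoint $0$ is a multiple of $V_\lambda=(\psi',c\psi'-\lambda\psi)$. In particular, for $\lambda=0$ it is a multiple of $\bU'$.
\item Let $E(\xi,\lambda)=\exp(-\lambda\int_0^\xi a_1^{-1})$. For $\RE\Lambda\ge0$ and $|\Lambda|\ge1$,
\[
\cB=\lambda E\big(\beta_\infty(\xi)+O(1/|\Lambda|)\big),
\]
uniformly for $\xi$ and $p$ in compact sets and $s$ bounded. Here $\beta_\infty>0$, and $\beta_\infty\to e^{2\xi}$ locally uniformly as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Divided by $s$, the equation has analytic coefficients and a regular singular point at $\xi=0$. In the recursion for $\psi=\sum\psi_n\xi^n$, the factor of $\psi_n$ is $\frac{2n}F(n-1+\Lambda)$, by \eqref{sonic}. For $n=1$ both sides are divisible by $\Lambda$, and we get $\psi_1=F(\lambda+b_0(0))/2$. For $n\ge2$ the factor does not vanish. Hence the method of Frobenius gives $\psi$. At $\lambda=0$ both $1$ and $H$ are solutions, and the values of $\psi_0,\psi_1$ identify $\psi(\cdot,0)$. Finally $D_+(0)-D_-(0)=c([aH']-\nu[H])/\mu=0$.

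(ii) If $\lambda\ne0$, then $\fm V\in H^2$ solves the equation in \eqref{ode}. The second solution of that equation behaves like $|\xi|^{1-\Lambda}$, or like $\log|\xi|$ if $\Lambda=1$, and is not in $H^2$. If $\lambda=0$, then $\fm V$ is constant and $aV_h'=(b_1-a')V_h-b_0\fm V$. The right side is continuous, so it must vanish at $0$ for $V_h'$ to be in $L^2$. Thus $\fm V=0$, and $V_h$ is a multiple of $H'$.

(iii) Put $g_1=a_2'+b_1/a_1$, which vanishes at $\xi=0$. The function $\varphi=\lambda\psi+a_1\psi'$ satisfies
\[
a_2\varphi'+(\lambda+g_1)\varphi=-\lambda(b_0-g_1)\psi.
\]
Let $g_2=(b_0-g_1)/(1-a_2/a_1)$, $\tilde\psi=\psi/E$ and $\vartheta=(\varphi+g_2\psi)/E$. Then $\tilde\psi(0)=1$, $\vartheta(0)=0$ and
\[
\tilde\psi'=\frac{\vartheta-g_2\tilde\psi}{a_1},\qquad
\vartheta'+\lambda\Big(\frac1{a_2}-\frac1{a_1}\Big)\vartheta=g_3\tilde\psi+g_4\vartheta,
\]
where $g_4=g_2/a_1-g_1/a_2$ and $g_3=g_2'-g_2g_4$. These coefficients do not depend on $\lambda$ and are analytic in $(\xi,s)$ up to $s=0$. We obtain
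\[
\vartheta(\xi)=\int_0^\xi e^{-\Lambda J(\xi,\xi')}e^{\int_{\xi'}^\xi g_4}(g_3\tilde\psi)(\xi')\,d\xi',\qquad
J(\xi,\xi')=\int_{\xi'}^\xi\Big(\frac s{a_2}-\frac s{a_1}\Big)\ge0.
\]
By Gronwall's inequality, $\tilde\psi$, $\vartheta$ and $\tilde\psi'$ are bounded uniformly in $\RE\Lambda\ge0$. The function $1/\partial_{\xi'}J$ is smooth, so one integration by parts gives $\vartheta=O(1/|\Lambda|)$. Since $\cB=-a_2\varphi-(\lambda a_1+\nu)\psi$, the claim follows with $\beta_\infty=|a_1|\exp(-\int_0^\xi g_2/a_1)$.
\end{proof}

\begin{lemma}\label{lem-T}
The spectral conditions in $\mathrm{(H1)}$--$\mathrm{(H2)}$ hold at $p$ if and only if $D_+$ has no zero in $\RE\lambda\ge0$ and $\cT=D_-/D_+$ satisfies
\begin{equation}\label{T}
|\cT(\lambda)|<1\quad(\RE\lambda\ge0,\ \lambda\ne0),\qquad
\lim_{\omega\to0}\frac{1-|\cT(i\omega)|^2}{\omega^2}>0.
\end{equation}
In that case $\cT(0)=1$ and $\cT'(0)<0$.
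\end{lemma}

\begin{proof}
(H1) says that $D_+(0)\ne0$ and that $|D_-|\ne|D_+|$ on the connected set $\{\RE\lambda\ge0\}\setminus\{0\}$. By Lemma \ref{lem-psi}(iii), $|D_-|<|D_+|$ for large real $\lambda$, and hence on the whole set. Near $0$ we have $\log\cT=T_1\lambda+T_2\lambda^2+\cdots$ with real coefficients, and $T_1<0$ by Hopf's lemma. The zeros of $\mathcal D$ near the origin solve $\log\cT=-i\theta$, so $\RE\lambda=T_2\theta^2/T_1^3+O(\theta^3)$. Thus (H2) means $T_2>0$, and the limit in \eqref{T} equals $2T_2$.
\end{proof}

\subsection{The equations near one shock}
By scaling,
\[
\bU(\xi;\kappa)=\big(\kappa^2H(\xi/\kappa^2),\ \kappa^3(cH(\xi/\kappa^2)-1/F)\big)
\]
is a travelling wave of speed $c\kappa$, with its sonic point at $0$. We define $A,B,\fm,\fh$ for this wave as above, with $c\kappa$ in place of $c$, and write $\bU_\kappa=\partial_\kappa\bU$. Differentiating the profile equation gives
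\begin{equation}\label{kernel}
(A\bU')'=B\bU',\qquad (A\bU_\kappa)'=B\bU_\kappa+c\bU'.
\end{equation}
We have $\fm\bU'=0$, and $\fm\bU_\kappa=\mu\psi(\cdot,0)$ at $\kappa=1$. In particular $\bU_\kappa(0)$ and $\bU'(0)$ are independent.

In the $j$th cell, $x_j<x<x_{j+1}$, we write
\[
U(x,t)=\bU(\xi;\kappa_j(t))+W_j(\xi,t),\qquad \xi=x-y_j(t).
\]
The parameters are defined by the Lipschitz ordinary differential equations
\begin{equation}\label{mod}
\dot\kappa_j\,\bU_\kappa(0;\kappa_j)-(\dot y_j-c\kappa_j)\,\bU'(0;\kappa_j)=W_j(0,t),
\qquad \kappa_j(0)=1,\quad y_j(0)=x_j^0-p_j.
\end{equation}
The $j$th shock is at $\xi_j^+=x_j-y_{j-1}$ as seen from its left, and at $\xi_j^-=x_j-y_j$ as seen from its right. Put
\[
\Theta(t)=\sup_j\big(\|W_j\|_{W^{1,\infty}}+|\kappa_j-1|+|\xi_j^--p_j|+|\xi_j^+-P(p_j)|\big),
\]
so that $\Theta(0)\le C\eps$.

\begin{lemma}\label{lem-local}
There is $\tau_0>0$ such that, if $\Theta(t_0)$ is small, the solution continues uniquely to $[t_0,t_0+\tau_0]$, with $\Theta(t)\le C(\Theta(t_0)+t-t_0)$.
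\end{lemma}

\begin{proof}
This is the classical construction by characteristics; see \cite{LY}. The Riemann invariants $R_{1,2}=u\mp2\sqrt h/F$ satisfy
\begin{equation}\label{Riem}
\partial_tR_i+\lambda_i\partial_xR_i=S:=1-u^2/h,\qquad \lambda_{1,2}=u\mp\sqrt h/F.
\end{equation}
Map each cell affinely onto a fixed interval. Both ends are noncharacteristic, and the only incoming quantity is $R_1$ at the right end. On the profile,
\begin{equation}\label{lop}
\fh(\partial_{R_1}U)=-\tfrac F2a_1^2\sqrt H\ne0.
\end{equation}
So \eqref{RH} gives the incoming value as a smooth function of the three outgoing traces at that shock. For times shorter than the crossing time of a cell, all outgoing characteristics come from $t=t_0$. The usual iteration is therefore bounded in $W^{1,\infty}$ and contracts in $L^\infty$ for a short time, uniformly in $j$. Along characteristics, $R_i$ and $\partial_xR_i$ change at a bounded rate. The time derivatives of the outgoing traces vanish for a train, so they are $O(\Theta(t_0)+t-t_0)$, and the same then holds for the incoming trace. This gives the bound on $\Theta$.
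\end{proof}

Until the proof of Theorem \ref{thm-main} we consider a solution on $[0,T]$ with
\begin{equation}\label{boot}
\Theta(t)\le\delta\qquad(0\le t\le T),
\end{equation}
where $\delta$ is small. No constant will depend on $T$ or $\delta$.

To the $j$th shock we attach the two half cells between it and the neighbouring sonic points. Let $X_j=(W^+,W^-,\Delta)$, where
\[
W^+(\rho)=W_{j-1}(\rho\xi_j^+),\quad W^-(\rho)=W_j(\rho\xi_j^-)\quad(0\le\rho\le1),\qquad \Delta=\kappa_{j-1}-\kappa_j.
\]
We write $\|X\|$, $|X|_\infty$ and $|X|_1$ for the $L^2$, $L^\infty$ and $H^1$ norms, each including $\Delta$. Let $d_j(t)$ be the $W^{1,\infty}$ norm of $X_j(t)$, and put
\[
\sD=\sum_jd_j^2,\qquad \sL=\sum_j\|X_j\|^2,\qquad \sK=\sum_j(\kappa_j-1)^2.
\]

For parameters $(\kappa,p)$, consider the shock of the wave $\bU(\cdot;\kappa)$ which joins the points $P_\kappa=\kappa^2P(p/\kappa^2)$ and $p$. By linear rescaling, regard $W^+$ and $W^-$ as functions on $[0,P_\kappa]$ and $[p,0]$. Define linear forms $k^\pm,n^\pm,\varsigma,v^\pm$ of $X$ by
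\begin{equation}\label{forms}
\begin{gathered}
W^\pm(0)=k^\pm\bU_\kappa(0)-n^\pm\bU'(0),\qquad
\varsigma\,[\bU_h]=[\fm W]+\Delta\,\fm\bU_\kappa(P_\kappa),\\
v^+=\varsigma-c\Delta-n^+,\qquad v^-=\varsigma-n^-,
\end{gathered}
\end{equation}
where $\bU_h$ is the first component of $\bU$. The \emph{residual} $r=(r^+,r^-,r_1,r_2)$ of a function $X(t)$ is defined by
\begin{subequations}\label{unit}
\begin{align}
\dot W^\pm+(AW^\pm)'-BW^\pm+k^\pm\bU_\kappa-n^\pm\bU'&=r^\pm,\label{unit-a}\\
\dot\Delta-k^++k^-&=r_1,\label{unit-b}\\
\big[\fh(\dot W+k\bU_\kappa+v\bU')\big]&=r_2,\label{unit-c}
\end{align}
\end{subequations}
where dots are time derivatives at fixed $\rho$.

\begin{lemma}\label{lem-unit}
With $(\kappa,p)=(\kappa_j(t),\xi_j^-(t))$, the residual of $X_j$ is $O(d_j^2)$ in $L^\infty$, and $\dot\xi_j^\pm=v^\pm+O(d_j^2)$. Consequently $|\dot X_j|_\infty\le Cd_j$. With the frozen parameters $(\kappa,p)=(1,p_j)$, the residual is $O(\delta d_j)$.
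\end{lemma}

\begin{proof}
By Galilean invariance, \eqref{RH} is unchanged when $q$ is replaced by $\fm U$. Since $[\fm\bU]=0$, its differential at the reference shock is $V\mapsto[\fh V]$. Its derivative with respect to $\xi_j^+$ is thus $\fh\bU'(P_\kappa)\neq0$. The implicit function theorem gives
\begin{equation}\label{xiplus}
\xi_j^+=P_\kappa+O(|X_j|_\infty).
\end{equation}
Next, $\dot x_j-c\kappa_j=[\fm U]/[h]=\varsigma+O(d_j^2)$. With \eqref{mod}, this gives the formulas for $\dot\xi_j^\pm$ and the bound on $r_1$. In a cell we have exactly
\[
\partial_tW+\big(f(\bU+W)-f(\bU)-\dot yW\big)_\xi=g(\bU+W)-g(\bU)+(\dot y-c\kappa)\bU'-\dot\kappa\bU_\kappa.
\]
Linearizing, passing to the variable $\rho$, and replacing $(\kappa_{j-1},\xi_j^+)$ by $(\kappa,P_\kappa)$ each cost $O(d_j^2)$. This bounds $r^\pm$, and hence $\dot X_j$. Finally, differentiating \eqref{RH} in time bounds $r_2$.
\end{proof}

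\subsection{Weighted estimates of the weak waves}
The next estimate does not use the spectral conditions.

\begin{proposition}\label{prop-damp}
There is $c_0>0$ such that, if $\delta$ is small, then $\sum_j\sup_{[0,T]}d_j^2<\infty$ and
\begin{equation}\label{damp}
\sD(t)\le Ce^{-c_0t}\eps^2+C\int_0^te^{-c_0(t-\tau)}\sL(\tau)\,d\tau.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the interior of a cell.} In the $j$th cell let $w_i=R_i-\bar R_i(\xi;\kappa_j)$, where $\bar R_i=R_i(\bU)$. Put $\ell_j=|X_j|_\infty+|X_{j+1}|_\infty$ and $\partial_i=\partial_t+(\lambda_i-\dot y_j)\partial_\xi$. By \eqref{Riem},
\[
\partial_iw_i=S(R)-S(\bar R)-\big(\lambda_i(R)-\lambda_i(\bar R)-\dot y_j+c\kappa_j\big)\bar R_i'-\dot\kappa_j\partial_\kappa\bar R_i=O(\ell_j).
\]
The characteristic flows are bi-Lipschitz, so this equation may be differentiated in $\xi$ along almost every characteristic. Let $C_{il}=\partial_{R_l}S-\bar R_i'\,\partial_{R_l}\lambda_i$, evaluated on the profile with $\kappa=1$. For $l\ne i$ we get
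\[
\partial_iw_i'=(C_{ii}-a_i')w_i'+C_{il}w_l'+O(\delta|w'|+\ell_j),\qquad
\partial_iw_l=(a_i-a_l)w_l'+O(\delta|w'|+\ell_j).
\]
Hence $Y_i=w_i'-C_{il}w_l/(a_i-a_l)$ satisfies
\[
\partial_iY_i=(C_{ii}-a_i')Y_i+O(\delta|Y|+\ell_j).
\]
Here
\[
\partial_{R_i}\lambda_i=\frac34,\qquad
\partial_{R_{1,2}}S=-\frac{\bar u}H\mp\frac{F\bar u^2}{2H^{3/2}},\qquad
\bar R_{1,2}'=\frac{H'}F\big(H^{-2}\mp H^{-1/2}\big).
\]

\emph{Step 2: the weights.} These formulas give $C_{22}(0)=0$. Thus
\[
Z_2=K\exp\Big(\int_0^\xi\frac{a_2'-C_{22}-s}{a_2}\Big)Y_2
\]
has a smooth weight and is damped at the rate $s$. The constant $K$ will be large.

For the first family, let $\omega_1=|a_1|^3\sqrt H$. Then $a_1\omega_1'/\omega_1=a_1'+\frac32\bar R_1'$. Since $a_1\bar R_1'=S$, the quantity $\omega_1Y_1$ is damped at the rate
\[
-\partial_{R_1}S-\frac34\bar R_1'
=\frac{\bar u}H+\frac{F\bar u^2}{2H^{3/2}}+\frac{3F(H-\bar u^2)}{4(1+H^{3/2})}.
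\]
This rate is positive. For $H\ge1$ this follows from $H-\bar u^2=aH'\ge0$. For $H<1$ it follows from $\frac3{4(1+H^{3/2})}<\frac1{2H^{3/2}}$. So $Z_1=e^{-\alpha\xi}\omega_1Y_1$ is still damped if $\alpha>0$ is small. Let $N_j(t)$ be the essential supremum of $\max(|Z_1|,|Z_2|)$ over the cell. For some $c_0>0$ independent of $K$,
\begin{equation}\label{Z}
\partial_i|Z_i|\le-2c_0|Z_i|+C_K(\delta N_j+\ell_j),\qquad i=1,2.
\end{equation}

\emph{Step 3: transmission through a shock.} Backward $2$-characteristics stay in the cell. Backward $1$-characteristics end at $t=0$ or on the shock $x_{j+1}$. Along that shock, the time derivative of $w_i$ is $-a_iY_i+O(\delta|Y|+\ell_j)$. By \eqref{unit-c} and \eqref{lop},
\[
|[\omega_1Y_1]|\le C(|Y_2^+|+|Y_2^-|+\ell_j)+C_K\delta(N_j+N_{j+1}).
\]
The transmission coefficient for $Z_1$ is therefore
\[
e^{-\alpha(P(p_{j+1})-p_{j+1})}\le\theta_0<1.
\]
Write $\phi^*(t)=\sup_{\tau\le t}e^{-c_0(t-\tau)}\phi(\tau)$ and $\eps_j=e_j(0;\mathbf p)$. Integrating \eqref{Z} gives
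\[
N_j^*\le\theta_0N_{j+1}^*+(C/K+C_K\delta)(N_j^*+N_{j+1}^*)+C_K(e^{-c_0t}\eps_j+\ell_j^*).
\]
Fix $K$ large and then take $\delta$ small. The $N_j^*$ are bounded in $j$, so iteration gives, for some $\theta_1<1$,
\begin{equation}\label{chain}
d_j^*\le C\sum_i\theta_1^{|i-j|}\big(e^{-c_0t}\eps_i+|X_i|_\infty^*\big).
\end{equation}

\emph{Step 4: summation.} The convolution in \eqref{chain} is bounded on $\ell^\infty$ and on $\ell^2$. Also $|X_i|^*_\infty\le C(\eps_{i-1}+\eps_i)+C\int_0^td_i^*$. Iterating the resulting integral inequality shows that $(d_j^*)\in\ell^2$. Next, for any $\eta>0$ we have $|X_j|_\infty\le\eta d_j+C_\eta\|X_j\|$. From $\frac d{dt}\|X_j\|^2\le C\|X_j\|d_j$ we also have
\[
(\|X_j\|^*)^2\le e^{-2c_0t}\|X_j(0)\|^2+Cd_j^*\int_0^te^{-c_0(t-\tau)}\|X_j\|\,d\tau.
\]
Take the $\ell^2$ norm in \eqref{chain}, insert these two bounds, and absorb the terms in $d_j^*$ by Young's inequality. This gives \eqref{damp}.
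\end{proof}

\subsection{Estimates of the linearized problem}
Freeze $(\kappa,p)=(1,p)$ with $p\in\cK$. Let $\mathcal L_\lambda X$ be the left side of \eqref{unit} with $d/dt$ replaced by $\lambda$. A \emph{mode} is a complex $X\in H^1$ with $\mathcal L_\lambda X=0$.

\begin{lemma}\label{lem-mode}
Let $X$ be a mode with $\RE\lambda\ge0$. Then $k^+=\cT(\lambda)k^-$, and $X=0$ if $k^-=0$. Near $\lambda=0$ there is an analytic family of modes $X(\lambda)$ with $X(0)\ne0$.
\end{lemma}

\begin{proof}
Let $\lambda\ne0$ and put
\begin{equation}\label{VW}
V^\pm=W^\pm+\frac{k^\pm}\lambda\bU_\kappa-\frac{\lambda n^\pm+ck^\pm}{\lambda^2}\bU',\qquad
y=\frac{\lambda\varsigma+ck^-}{\lambda^2}.
\end{equation}
By \eqref{kernel}, equation \eqref{unit-a} becomes \eqref{linV}. Since $\lambda\Delta=k^+-k^-$ and $[\fm\bU_\kappa]=c[H]$, the definition of $\varsigma$ and \eqref{unit-c} become \eqref{linRH}. Now $\fm V^\pm(0)=(1+1/\lambda)\mu k^\pm$, so Lemma \ref{lem-psi}(ii) gives
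\begin{equation}\label{Vk}
V^\pm=-\lambda^{-2}(1+\lambda)\mu k^\pm V_\lambda.
\end{equation}
Thus \eqref{linRH} says that $k^+D_+=k^-D_-$. If $k^-=0$, then $k^+=\Delta=0$ and $\lambda W^\pm=n^\pm\bU'$. At $\xi=0$ this gives $(1+\lambda)n^\pm=0$, so $X=0$.

Let $\lambda=0$. Then $k^+=k^-$ by \eqref{unit-b}. If both vanish, $W^\pm-n^\pm\bU_\kappa/c$ solves \eqref{linV} and is a multiple of $\bU'$. Comparing with $W^\pm(0)=-n^\pm\bU'(0)$ gives $n^\pm=0$ and $W^\pm=0$. The coefficient of $\Delta$ in $[v\,\fh\bU']$ is
\begin{equation}\label{coef}
\nu\,\fm\bU_\kappa(P)-c\,(aH')(P)=-\mu D_+(0)\ne0,
\end{equation}
so \eqref{unit-c} gives $\Delta=0$.

Conversely, take $k^-=1$ and $k^+=\cT(\lambda)$ for small $\lambda\ne0$. Then \eqref{Vk}, \eqref{VW} and the first identity in \eqref{forms} determine $n^\pm$ and $W^\pm$. With $\Delta=(k^+-k^-)/\lambda$, this is a meromorphic family of nonzero modes. Multiply it by a suitable power of $\lambda$.
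\end{proof}

The residual in Lemma \ref{lem-unit} has no derivative to spare, while regularity at the sonic point is what singles out $\psi$. For this reason we use compactness in place of a resolvent bound.

\begin{proposition}\label{prop-lin}
Let $0\le\gamma_1\le\gamma_2<\infty$. Let $\fq_p$, $p\in\cK$, be Hermitian forms which are bounded for $|\cdot|_\infty$ and continuous in $p$. Suppose that $\fq_p(X)>0$ for every nonzero mode with $\gamma_1\le\RE\lambda\le\gamma_2$. Then for each $\eta>0$ there are $M,M'>0$ such that
\begin{equation}\label{lin}
\begin{split}
\int_{t_1}^{t_2}e^{-2\gamma t}\|X\|^2dt\le{}&\int_{t_1}^{t_2}e^{-2\gamma t}\big(\eta|X|_1^2+M\fq_p(X)+M'\|r\|^2\big)dt\\
&+M'\sum_{i=1,2}e^{-2\gamma t_i}|X(t_i)|_1^2
\end{split}
\end{equation}
for all $p\in\cK$, $\gamma\in[\gamma_1,\gamma_2]$, $t_1<t_2$, and all $X$ which are Lipschitz in $(\rho,t)$ and have residual $r$.
\end{proposition}

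\begin{proof}
By \eqref{unit-a}, \eqref{unit-b} and interpolation,
\begin{equation}\label{hf}
|\lambda|\,\|X\|\le C|X|_1+\|\mathcal L_\lambda X\|,\qquad |X|_\infty^2\le C\|X\|\,|X|_1.
\end{equation}
First, there is $M$ such that all modes in the strip satisfy
\begin{equation}\label{exact}
\|X\|^2\le\tfrac\eta2|X|_1^2+M\fq_p(X).
\end{equation}
Otherwise there are modes with $|X_n|_1=1$ and $\|X_n\|^2>\eta/2+n\fq_{p_n}(X_n)$. By \eqref{hf}, $\lambda_n$ is bounded. A subsequence converges, weakly in $H^1$ and uniformly, to a nonzero mode with $\fq_p=0$. This is excluded by hypothesis.

Second, there is $M''$ such that, for all $X\in H^1$ and $\lambda$ in the strip,
\begin{equation}\label{freq}
\|X\|^2\le\eta|X|_1^2+M\fq_p(X)+M''\|\mathcal L_\lambda X\|^2.
\end{equation}
Otherwise take $X_n$ with $|X_n|_1=1$ which violates this for $M''=n$. Then $\mathcal L_{\lambda_n}X_n\to0$, and $|X_n|_\infty$ is bounded below. By \eqref{hf}, $\lambda_n$ is again bounded. The limit is a mode with $|X|_1\le1$ and $\|X\|^2\ge\eta+M\fq_p(X)$, contrary to \eqref{exact}.

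Now extend $X(t)$ so that it decreases linearly to zero on the unit intervals next to $[t_1,t_2]$. There its $H^1$ norm and its residual are $O(|X(t_i)|_1)$. Apply \eqref{freq} to its Laplace transform on $\RE\lambda=\gamma$. Plancherel's theorem gives \eqref{lin}.
\end{proof}

\section{Global entropy solutions near a train of roll waves}\label{sec-global}

\subsection{Averaged equations}
We fix a shock and omit the index $j$. Thus $\kappa=\kappa_j$, $\xi^-=\xi_j^-$, and $\dot\kappa=k^-$.

\begin{lemma}\label{lem-avg}
There are real functions $\mathsf A,\mathsf B$ and real linear forms $M_1(X),M_2(X)$, bounded by $C|X|_\infty$, which depend smoothly on $(\kappa,\xi^-)$ near $\{1\}\times\cK$ and satisfy
\begin{equation}\label{avg}
\dot\xi^-=\mathsf A\dot\kappa+\frac{d}{dt}M_1+O(d^2),\qquad
\Delta=\mathsf B\dot\kappa+\frac d{dt}M_2+O(d^2).
\end{equation}
With the parameters frozen at $(1,p)$, every mode satisfies
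\begin{equation}\label{avg-mode}
\Delta=\mathsf Bk^-+\lambda M_2(X).
\end{equation}
\end{lemma}

\begin{proof}
Call a linear form of $X$ \emph{reducible} if, along the solution, it has an expression like the right sides of \eqref{avg}. Since $\dot\kappa$ and $\dot\xi^-$ are $O(d)$, reducible forms can be added, and multiplied by smooth functions of $(\kappa,\xi^-)$. We use \eqref{unit} with the residual $O(d^2)$ of Lemma \ref{lem-unit}.

The form $k^-$ is reducible, and so is $k^+$ by \eqref{unit-b}.

Let $l=\nabla R_2(\bU(0))$, so that $lA(0)=0$. Multiply \eqref{unit-a} by $l$, average over a short interval ending at $0$, and shrink the interval. The term $lAW'$ disappears in the limit. By \eqref{kernel}, at $\xi=0$ we have $l(A'-B)\bU'=0$ and $l(A'-B)\bU_\kappa=c\,l\bU'$. Therefore
\[
n^\pm\,l\bU'(0)=l\dot W^\pm(0)+k^\pm\,l(\bU_\kappa+c\bU')(0)+O(d^2).
\]
Since $l\bU'(0)=\bar R_2'(0)\neq0$, the forms $n^\pm$ are reducible.

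Next integrate the first component of \eqref{unit-a}, which is the mass balance, over each half cell. This expresses the value of $\fm W^\pm$ at the shock through $k^\pm$, $n^\pm$ and $\frac d{dt}\int W_h^\pm$, up to $O(d^2)$. So these values are reducible. By \eqref{forms}, each $v^\pm$ is then a multiple of $\Delta$ plus a reducible form.

Finally, $[v\,\fh\bU']$ is reducible by \eqref{unit-c}, and the coefficient of $\Delta$ in it is nonzero by \eqref{coef}. Hence $\Delta$ and $v^-$ are reducible, which is \eqref{avg}. The same linear operations apply to a mode, because the average of $|\xi W'|$ over a shrinking interval tends to zero for $W\in H^1$. They give \eqref{avg-mode}.
\end{proof}

With the parameters frozen at $(1,p)$, define
\begin{equation}\label{q}
\fq_p(X)=2\RE\big(\overline{k^-}M_2(X)\big)-|\Delta|^2.
\end{equation}

\begin{lemma}\label{lem-q}
For $p\in\cK$ we have $\mathsf B(1,p)<0$, and $\fq_p(X)>0$ for every nonzero mode with $\RE\lambda=0$.
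\end{lemma}

\begin{proof}
Let $\lambda=i\omega\ne0$. From $k^+/\lambda=k^-/\lambda+\Delta$ and \eqref{avg-mode},
\[
\frac{|k^+|^2-|k^-|^2}{\omega^2}=|\Delta|^2+2\RE\Big(\overline{k^-/\lambda}\,(\mathsf Bk^-+\lambda M_2)\Big)=-\fq_p(X).
\]
Hence $\fq_p(X)=\omega^{-2}(1-|\cT(i\omega)|^2)|k^-|^2$, which is positive by Lemmas \ref{lem-T} and \ref{lem-mode}. By Lemma \ref{lem-mode}, the modes at $\lambda=0$ are the multiples of $X(0)$, and $X(0)$ has $k^-\ne0$. Let $\omega\to0$ along the family $X(i\omega)$. Then \eqref{T} gives $\fq_p(X(0))>0$. Also $\Delta=\lambda^{-1}(\cT-1)k^-$ and \eqref{avg-mode} give $\mathsf B(1,p)=\cT'(0)<0$.
\end{proof}

\subsection{A functional for the slow variables}
Near $\{1\}\times\cK$, solve by characteristics the linear equations
\begin{align*}
\Phi_\kappa+\mathsf A\Phi_p&=2(\kappa-1)\mathsf B,&\Phi(1,p)&=0,\\
\zeta_\kappa+\mathsf A\zeta_p&=0,&\zeta(1,p)&=p.
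\end{align*}
Evaluating at $(\kappa_j,\xi_j^-)$ and $X_j$, put
\[
\mathcal E_j=-\Phi+\Phi_pM_1-2(\kappa_j-1)M_2,\qquad \zeta_j=\zeta-\zeta_pM_1.
\]
By \eqref{avg}, $\zeta_j$ is an adiabatic invariant:
\begin{equation}\label{zeta}
|\dot\zeta_j|\le Cd_j^2,\qquad |\zeta_j-\xi_j^-|\le C(|\kappa_j-1|+d_j).
\end{equation}

\begin{lemma}\label{lem-energy}
If $\delta$ is small, there is $c_1>0$ such that, for $0\le t\le T$,
\begin{equation}\label{energy}
c_1\sK(t)+\int_0^t\sum_j\fq_{p_j}(X_j)\,d\tau\le C\sD(t)+C\delta\int_0^t\sD\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Phi=(\mathsf B(1,p_j)+O(\delta))(\kappa-1)^2$, and $\Phi_p$ vanishes to second order at $\kappa=1$. So the first equation in \eqref{avg} gives
\[
\frac d{dt}(\Phi-\Phi_pM_1)=2(\kappa-1)\mathsf B\dot\kappa+O(\delta d^2).
\]
Insert the second equation into $(\kappa_{j-1}-1)^2-(\kappa_j-1)^2=\Delta^2+2(\kappa-1)\Delta$. This yields
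\[
\dot{\mathcal E}_j+\fq_{p_j}(X_j)=(\kappa_j-1)^2-(\kappa_{j-1}-1)^2+O(\delta d_j^2).
\]
Integrate in time and sum over $j$. By Proposition \ref{prop-damp} and $|\dot\kappa_j|\le Cd_j$, all sums converge absolutely, so the differences on the right cancel. It remains to note that $\mathcal E_j(0)=0$, and that $\mathcal E_j\ge c_1(\kappa_j-1)^2-Cd_j^2$ by Lemma \ref{lem-q}.
\end{proof}

\subsection{Global estimates}
We may assume $\eps>0$. Let $I(t)=\eps^2+\int_0^t\sD\,d\tau$.

\begin{proposition}\label{prop-global}
If $\delta$ is small, then \eqref{boot} implies
\begin{equation}\label{global}
\sK(t)+\sD(t)+I(t)\le C\eps^2\qquad(0\le t\le T).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the imaginary axis.} By \eqref{damp}, $I(t)\le C\eps^2+C\int_0^t\sL$. Apply Proposition \ref{prop-lin} to each $X_j$ on $[0,t]$, with $\gamma_1=\gamma_2=0$ and the form \eqref{q}. Summing over $j$ and using \eqref{energy}, we get
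\[
\int_0^t\sL+c_1M\sK(t)\le(C\eta+C_\eta\delta)\int_0^t\sD+C_\eta(\eps^2+\sD(t)).
\]
Fix $\eta$ small and then take $\delta$ small. Together with \eqref{damp}, this gives constants $C_0,C_1\ge1$ such that
\begin{equation}\label{two}
\sK(t)+I(t)\le C_0(\eps^2+\sD(t)),\qquad \sD(t)\le C_1I(t).
\end{equation}
It is therefore enough to bound $I(T)$.

Suppose that $I(t_0)=2C_0\eps^2$ for some $t_0<T$, as otherwise there is nothing to prove. By \eqref{two}, with $\gamma_1=1/(4C_0)$ and $\gamma_2=C_1/2$,
\begin{equation}\label{rate}
2\gamma_1I\le I'=\sD\le2\gamma_2I\qquad\text{a.e. on }[t_0,T].
\end{equation}
We show that this exponential growth can last only for a bounded time.

\emph{Step 2: the right half plane.} Let $L\ge1/\gamma_1$, and suppose that $T-t_0>\gamma_2L^2+L$. By \eqref{rate}, the function $\log I(t)-(t-t_0)^2/L^2$ attains its maximum over $[t_0,T]$ at a point $t_*=t_0+\gamma L^2$ with $\gamma\in[\gamma_1,\gamma_2]$. The interval $[t_1,t_2]=[t_*-L,t_*+L]$ lies in $[t_0,T]$, and on it
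\[
I(t)\le e^{1+2\gamma(t-t_*)}I(t_*).
\]
For $0<b\le\gamma_1$, the weight $m(t)=e^{-2\gamma(t-t_*)-2b|t-t_*|}$ is nonincreasing, and
\begin{equation}\label{ends}
m(t_i)I(t_i)\le e^{1-2bL}I(t_*),\qquad i=1,2.
\end{equation}
By \eqref{damp} and the monotonicity of $m$,
\[
\int_{t_1}^{t_2}m\sD\le C\int_{t_1}^{t_2}m\sL+Cm(t_1)I(t_1).
\]

We now apply Proposition \ref{prop-lin} with the form $|k^-|^2-|k^+|^2$. It is positive on the nonzero modes with $\RE\lambda\ge\gamma_1$, by Lemmas \ref{lem-T} and \ref{lem-mode}. Its sum over $j$ vanishes, because $k^+(X_j)$ and $k^-(X_{j-1})$ are the same linear form of $W_{j-1}(0)$. We take the functions $e^{-b|t-t_*|}X_j$, whose residuals are $O((\delta+b)e^{-b|t-t_*|}d_j)$. With \eqref{two} and \eqref{ends}, we obtain
\[
\int_{t_1}^{t_2}m\sD\le\big(C\eta+C_\eta(\delta+b)^2\big)\int_{t_1}^{t_2}m\sD+C_\eta e^{-2bL}I(t_*).
\]
Fix $\eta$, and then $b$ and $\delta$, so that the first term is absorbed. These choices do not depend on $L$. On the other hand, \eqref{rate} gives
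\[
\int_{t_*}^{t_*+1}m\sD\ge2\gamma_1e^{-4\gamma_2}I(t_*).
\]
The two bounds are incompatible if $L$ is a large constant. Hence $T-t_0\le\gamma_2L^2+L$, and \eqref{rate} yields $I(T)\le C\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $\delta$ as in Proposition \ref{prop-global}, and suppose that \eqref{boot} holds on $[0,T]$. By \eqref{zeta},
\[
|\xi_j^-(t)-p_j|\le C\Big(|\kappa_j(t)-1|+d_j(t)+d_j(0)+\int_0^td_j^2\,d\tau\Big).
\]
By \eqref{global} and \eqref{xiplus}, the sequences $\xi_j^--p_j$ and $\xi_j^+-P(p_j)$ have $\ell^2$ norms at most $C\eps$. In particular $\Theta\le C\eps$ on $[0,T]$. If $\eps_0$ is small compared with $\delta$, Lemma \ref{lem-local} extends the solution, with \eqref{boot}, by a time independent of $T$. So the solution is global and unique, and \eqref{global} holds for all $t$. Its jumps are close to those of the train, so they are Lax shocks.

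We have $\dot x_j=c\kappa_j+O(d_j)$. For any train $\tilde{\mathbf p}$ close to $\mathbf p$, we also have
\[
e_j(t;\tilde{\mathbf p})\le C\big(d_j+d_{j+1}+|\kappa_j-1|+|\xi_j^--\tilde p_j|+|\xi_{j+1}^--\tilde p_{j+1}|\big).
\]
Taking $\tilde{\mathbf p}=\mathbf p$ gives (i).

Since $\sL\le C\sD$ is integrable, \eqref{damp} shows that $\sD(t)\to0$. Therefore
\[
\sup_j(\kappa_j-1)^2\le\sum_j|\kappa_{j-1}-\kappa_j|\,\big(|\kappa_{j-1}-1|+|\kappa_j-1|\big)\le C\sqrt{\sD\sK}\longrightarrow0.
\]
By \eqref{zeta}, the limits $p_j^\infty=\lim_{t\to\infty}\zeta_j(t)$ exist, and $|\zeta_j(t)-p_j^\infty|\le C\int_t^\infty\sD$. Hence $\xi_j^-\to p_j^\infty$ uniformly in $j$, and $\|\mathbf p^\infty-\mathbf p\|_{\ell^2}\le C\eps$ by Fatou's lemma. Taking $\tilde{\mathbf p}=\mathbf p^\infty$ gives (ii).
\end{proof}

\section{Spectral stability for Froude numbers close to two}\label{sec-spec}

\subsection{The limit problem}
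Put $\lambda=s\Lambda$, divide \eqref{ode} and $\cB$ by $s$, and let $s=0$. By \eqref{limit} we obtain
\begin{equation}\label{lim-ode}
z\psi''=(z-\Lambda)\psi'+2\Lambda\psi,\qquad \cB^0=z\psi'+(\Lambda-1)\psi,
\end{equation}
with $z=e^\xi-1$, $\psi(0)=1$ and $\psi'(0)=2$. The two sides of the shock are at $z=\pm z_0$, where $z_0=1-e^p$. Let $\cB^0_\pm(\Lambda)$ be the values of $\cB^0$ there, and put $G_0=|\cB_+^0|^2-|\cB_-^0|^2$.

\begin{lemma}\label{lem-limit}
If $\sigma=2z_0^2-1$ is positive and small enough, then
\[
\cB^0_\pm(0)=\sigma,\qquad G_0(\Lambda)\ge|\Lambda|^2+\sigma\RE\Lambda\quad\text{for }\RE\Lambda\ge0.
\]
\end{lemma}

\begin{proof}
At $\Lambda=0$ we have $\psi=1+2z$ and $\cB^0=2z^2-1$. Write
\[
\psi=1+2z+\Lambda\chi,\qquad \cB^0=2z^2-1+\Lambda\beta,\qquad \beta=(1+z)^2(1+\Gamma).
\]
Then $\chi=O(z^2)$ and $\Gamma=0$ at $z=0$. Equation \eqref{lim-ode} gives $(\cB^0)'=2(\cB^0+\psi)$. In the variable $\tau=z/(1+z)$, this identity and the definition of $\cB^0$ become
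\[
\frac{d\Gamma}{d\tau}=2(1-\tau)\chi,\qquad
\tau\frac{d\chi}{d\tau}+(\Lambda-1)\chi=\frac{\tau^2+\Gamma}{(1-\tau)^2}.
\]
For $\RE\Lambda\ge0$, the second equation gives
\[
\chi(\tau)=\int_0^1\rho^{\Lambda-2}\,\frac{\rho^2\tau^2+\Gamma(\rho\tau)}{(1-\rho\tau)^2}\,d\rho.
\]
Let $N$ be the supremum of $|\Gamma(\tau')|/|\tau'|^3$ for $\tau'$ between $0$ and $\tau$. It is finite by the first equation. We have
\[
\int_0^1\frac{d\rho}{(1-\rho\tau)^2}=\frac1{1-\tau},\qquad
\int_0^1\frac{\rho\,d\rho}{(1-\rho\tau)^2}\le\frac{\iota}{1-\tau}.
\]
Here $\iota=1$ for $0<\tau<1$. For $\tau<0$ we may take $\iota=1/2$, because $(1-\rho\tau)^{-2}$ then decreases in $\rho$. It follows that $|d\Gamma/d\tau|\le2\tau^2+2\iota N|\tau|^3$. Hence $N\le\frac23+\frac12\iota|\tau|N$, and
\begin{equation}\label{Gamma}
|\Gamma(\tau)|\le\frac{2|\tau|^3}{3(1-\iota|\tau|/2)}\qquad\text{if }\iota|\tau|<2.
\end{equation}

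At $z=1/\sqrt2$ we have $\tau=\sqrt2-1$ and $(1+z)^2>2.91$, and \eqref{Gamma} gives $|\Gamma|<0.06$. At $z=-1/\sqrt2$ we have $\tau=-\sqrt2-1$ and $(1+z)^2<0.086$, and \eqref{Gamma} gives $|\Gamma|<24$. These bounds are continuous in $z$. So, for $z_0$ near $1/\sqrt2$ and all $\RE\Lambda\ge0$, the values $\beta_\pm$ of $\beta$ at $\pm z_0$ satisfy
\[
\RE\beta_+\ge2.7,\qquad |\beta_-|\le2.2.
\]
The functions $\beta_\pm$ are bounded in the half plane, analytic near $\Lambda=0$, and real at $0$. Hence $\beta_+-\beta_-$ is a real number not less than $1/2$, plus $O(|\Lambda|)$. Therefore
\[
G_0=|\Lambda|^2(|\beta_+|^2-|\beta_-|^2)+2\sigma\RE\big(\Lambda(\beta_+-\beta_-)\big)
\ge(2-C\sigma)|\Lambda|^2+\sigma\RE\Lambda,
\]
with $C$ independent of $\sigma$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm-spec}}
Let $\cK_0$ be a compact interval of values of $p$, of positive length, on which Lemma \ref{lem-limit} applies. Then $\sigma$ has a positive lower bound on $\cK_0$. Let $E_+$ and $E_-$ be the values of $E(\cdot,s\Lambda)$ at $P(p)$ and $p$, and put
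\[
G_s(\Lambda)=\Big|\frac{D_+(s\Lambda)}{sE_+}\Big|^2-\Big|\frac{D_-(s\Lambda)}{sE_-}\Big|^2.
\]
All limits below are uniform in $p\in\cK_0$.

By Lemma \ref{lem-psi}(iii), there is $R$ such that $G_s>0$ for $\RE\Lambda\ge0$, $|\Lambda|\ge R$ and all small $s$. By Lemma \ref{lem-psi}(i), $G_s\to G_0$ in $C^2$ on the half disc $\{\RE\Lambda\ge0,\ |\Lambda|\le R\}$. Each $G_s$ vanishes at $0$ and is even in $\operatorname{Im}\Lambda$. By Taylor's formula,
\[
|G_s-G_0|\le o(1)\,(\RE\Lambda+|\Lambda|^2)\qquad\text{as }s\to0
\]
on the half disc. Lemma \ref{lem-limit} then gives $G_s\ge|\Lambda|^2/2$ there, if $s$ is small.

For $\RE\Lambda\ge0$ we have $|E_+|\ge1\ge|E_-|$, so $|D_+|^2-|D_-|^2\ge s^2G_s$. Also $D_+(0)/s\to\sigma>0$. Thus $D_+$ has no zero in $\RE\lambda\ge0$, and \eqref{T} holds. Lemma \ref{lem-T} completes the proof. \qed

\end{document}
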